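\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}

\title{A Self-dual Approach to Logarithmic Rates in the\\ Hydrodynamics of Non-convex Gradient Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With a uniformly convex interaction, the Langevin dynamics of a gradient interface on a lattice of side $N$ approaches its hydrodynamic limit at an algebraic rate. We show that without convexity the worst-case rate is logarithmic. For periodic finite-range interactions that are convex up to terms of lower growth, the mean square error is $O((\log N)^{-\alpha})$, in every dimension and at every temperature, with no hypothesis on the Gibbs states. The proof shows that the dynamics almost annihilates a self-dual functional, although its drift is not monotone. In every dimension $d\ge2$, we then construct a smooth bounded family of such interactions over which the worst mean square error is at least $c(\log N)^{-2}$.
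\end{abstract}

\section{Introduction}

A monotone evolution equation can be encoded in a non-negative convex functional, built from a self-dual Lagrangian, that vanishes exactly at the solution. Boroushaki and Ghoussoub \cite{BG} carried this principle over to stochastic equations by letting It\^o's formula play the part of the chain rule. The value of such a functional at any other process bounds its distance to the solution. We use this feature, for a system whose drift is \emph{not} monotone, to find out how fast a non-convex random interface approaches its hydrodynamic limit.

The interface is a height function $\phi$ on $\T_N=(\Z/N\Z)^d$ with an energy $\cH(\nabla\phi)$. It evolves by
\begin{equation}\label{sde}
d\phi_s(x)=\big(\dv j(x)+N^{-1}f(x/N)\big)\,ds+\sqrt2\,dB_s(x),
\end{equation}
where $j(x)=\partial\cH/\partial(\nabla\phi(x))\in\R^d$ is the stress, $f$ is a force on $\T^d=\R^d/\Z^d$, and the $B(x)$ are independent Brownian motions. The profile $h^N(t,\theta)=N^{-1}\phi_{N^2t}(\lfloor N\theta\rfloor)$ is to be compared with the solution of
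\begin{equation}\label{pde}
\begin{cases}
\partial_th=\dv D\sigma(\nabla h)+f &\text{in }(0,T)\times\T^d,\\
h(0)=h_0,
\end{cases}
\end{equation}
where $\sigma$ is the surface tension. Write $\|\cdot\|$ for the norm of $L^2(\T^d)$. We prove that for Lipschitz $h_0$ and $f$, and any initial law,
\begin{equation}\label{upper}
\E\|h^N(t)-h(t)\|^2\le \E\|h^N(0)-h_0\|^2+\frac{C}{(\log N)^{\alpha}}\big(1+\E\|h^N(0)\|^2\big).
\end{equation}
The interaction enters $C$ and $\alpha>0$ only through its range, its period and its growth and continuity bounds, so the estimate is uniform across phase transitions. We also prove that for $d\ge2$ the logarithm cannot be removed: \eqref{upper} fails for every $\alpha>2$, and hence with any power of $N$ in place of $(\log N)^\alpha$. We do not identify the best $\alpha$. The lower bound concerns the worst case over a fixed family of interactions, and we do not decide whether a single interaction can have a non-algebraic rate as $N\to\infty$.

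The derivation of \eqref{pde} for uniformly convex nearest-neighbour potentials is due to Funaki and Spohn \cite{FS}, and to Nishikawa \cite{Ni} for Dirichlet data. Armstrong and Dario \cite{AD} obtained an $L^2$ error of order $N^{-1/2}$, up to a logarithm when $d=2$, with a constant that depends on the potential only through bounds on its second derivative. Dario \cite{Da} extended their approach to a class of degenerate convex potentials. In dimension one, where no phase transition occurs, certain non-convex potentials are accessible to the two-scale method of \cite{GOVW}. In higher dimensions the closest work is that of Deuschel, Nishikawa and Vignaud \cite{DNV}. They prove convergence, without a rate, assuming that $\sigma$ is uniformly convex and that each tilt carries a unique ergodic Gibbs state. Uniqueness fails in the model of Biskup and Koteck\'y \cite{BK}, which \cite{DNV} singles out as an open problem. For the equilibrium theory of non-convex models, including the convexity of $\sigma$, we refer to \cite{KL} and to the recent paper \cite{BCS}. We know of no earlier bound on the speed of convergence, from above or from below, when phases coexist.

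The variational principle behind our proof originates with Brezis--Ekeland \cite{BE} and Nayroles \cite{Na}. Its self-dual form was developed in \cite{GT,G}, and Armstrong and Mourrat \cite{AM} used it to obtain error estimates in the homogenization of uniformly monotone equations. To see how it enters here, let $L(P,J)=\sigma(P)+\sigma^*(J)$. If $\partial_tu=\dv J+f$, then
\begin{equation}\label{BE}
\int_0^t\!\!\int\big(L(\nabla u,J)-fu\big)+\tfrac12\|u(t)\|^2-\tfrac12\|u(0)\|^2
=\int_0^t\!\!\int\big(L(\nabla u,J)-\nabla u\cdot J\big).
\end{equation}
This is non-negative, and it is zero exactly when $J=D\sigma(\nabla u)$. Following \cite{BG}, we evaluate the left-hand side on the random process by It\^o's formula. With $\avg$ denoting a spatial average, and up to the discretization of $f$, that formula reads
\begin{equation}\label{ito}
\frac{d}{dt}\,\tfrac12\E\|h^N\|^2=-\E\big[\avg (j\cdot\nabla\phi)-1\big]+\E\int fh^N .
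\end{equation}
The It\^o correction, here the constant $1$, survives in the limit. The functional is therefore small provided that, on mesoscopic cubes and in the mean,
\begin{equation}\label{key}
\avg(j\cdot\nabla\phi)-1\ \ge\ L(\avg\nabla\phi,\avg j)-\text{small}.
\end{equation}
We prove a truncated form of \eqref{key} for every Gibbs measure in a cube, with an algebraic error. The tool is a map that pulls two independent interfaces apart and folds them back, exchanging their gradients on thin layers. It combines the needle variations of Weierstrass with the idea of swapping two surfaces, which Sheffield \cite{Sh} used for convex potentials. Its Jacobian produces precisely the It\^o correction. The logarithm in \eqref{upper} arises because equilibrium can be guaranteed only in cubes of logarithmic volume.

Section \ref{elements} sets up the Lagrangian and the Gibbs measures. Section \ref{folding} shows that free energies in a cube are almost convex, and Section \ref{selfdual} derives \eqref{key}. The upper bound, together with an estimate on the stress, is Theorem \ref{main}. Section \ref{examples} lists some models that it covers. The lower bound is Theorem \ref{lower}.

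\section{Elements of self-duality and of gradient Gibbs measures}\label{elements}

Fix $d\ge1$, $p>1$, $0<\kappa\le\min(1,p-1)$, $K\ge1$ and an integer $r\ge1$, and let $p'=p/(p-1)$. The constants $C,c>0$ depend on these numbers, and on the parameters $M,M_0,T$ once these are introduced. The exponent $\alpha\in(0,1]$ depends only on $d,p,\kappa$ and may decrease from line to line.

\subsection{The Lagrangian of the macroscopic equation}

Let $\sigma:\R^d\to\R$ be convex and $C^1$, with
\begin{gather}
\xi\cdot D\sigma(\xi)\ge c|\xi|^p-C,\qquad |D\sigma(\xi)|\le C(1+|\xi|)^{p-1},\label{growth}\\
\sigma(\xi)\le\sigma(\eta)+D\sigma(\eta)\cdot(\xi-\eta)+C_M|\xi-\eta|^{1+\kappa}\quad\text{for }|\xi|,|\eta|\le M.\label{taylor}
\end{gather}
For $h_0,f\in L^2$, equation \eqref{pde} has a unique solution $h\in C([0,T];L^2)$ with $\nabla h\in L^p$, and $h$ satisfies the energy identity (see \cite{Br}). Two solutions obey
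\begin{equation}\label{contract}
\|h(t)-h'(t)\|\le\|h_0-h_0'\|+t\|f-f'\|.
\end{equation}
The same holds in $L^\infty$, by the comparison principle. Comparing $h$ with zero and with its own translates, we see that if $h_0$ and $f$ have supremum norms and Lipschitz constants at most $M_0$, then those of $h(t)$ are at most $M_0(1+t)$.

The self-dual Lagrangian $\sigma(P)+\sigma^*(J)$ is the increasing limit, as $M\to\infty$, of
\[
L_M(P,J)=\sup_{|\eta|\le M}\{\sigma(\eta)+D\sigma(\eta)\cdot(P-\eta)\}+\sup_{|\xi|\le M}\{\xi\cdot J-\sigma(\xi)\}.
\]
Each $L_M$ is globally Lipschitz. Put $\Theta(z)=\min(|z|,|z|^{1+1/\kappa})$.

\begin{lem}\label{gap}
If $|\eta|\le M-1$ and $q=D\sigma(\eta)$, then for all $P,J\in\R^d$,
\[
L_M(P,J)-\eta\cdot J-q\cdot P+\eta\cdot q\ge c\,\Theta(J-q).
\]
\end{lem}
\begin{proof}
Use $\eta$ in the first supremum and $\xi=\eta+v$, with $|v|\le1$, in the second. By \eqref{taylor}, the left-hand side is at least $v\cdot(J-q)-C|v|^{1+\kappa}$. Now optimize in $v$.
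\end{proof}

\subsection{The interactions}

We write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$ and $\dv a(x)=\sum_i(a_i(x)-a_i(x-e_i))$. For a vector field $a$ on $\T_N$, with $N$ a multiple of $r$, let
\[
\cH(a)=\sum_{x}\Big(\sum_{i=1}^dV(a_i(x))+W_x(a)\Big).
\]
Here $W_x$ depends only on the $a(y)$ with $|y-x|_\infty\le r$, and $W_{x+rz}(a)=W_x(a(\cdot+rz))$ for $z\in\Z^d$. The functions $V$ and $W_x$ are $C^2$ and vanish at $0$. With $|a|$ the norm of the variables involved, we assume:
\begin{description}
\item[$(A_1)$] $V$ is convex, $|V'(0)|\le K$ and $zV'(z)\ge K^{-1}|z|^p-K$.
\item[$(A_2)$] $|DW_x(a)|\le K(1+|a|)^{p-1-\kappa}$.
\item[$(A_3)$] For $U=V$ and $U=W_x$, $\ |DU(a)-DU(b)|\le K|a-b|^\kappa(1+|a|+|b|)^{p-1-\kappa}$.
\end{description}
No smallness is required of $W$, and a change of temperature only changes $K$. For multiples $n$ of $r$, define
\[
Z_n(\xi)=\int_{\{\phi:\T_n\to\R,\ \phi(0)=0\}}e^{-\cH(\xi+\nabla\phi)}d\phi,\qquad
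\sigma_n(\xi)=-n^{-d}\log\frac{Z_n(\xi)}{Z_n(0)} .
\]
As in \cite{FS,DNV}, the surface tension is $\sigma=\lim\sigma_n$. Its existence, its convexity and \eqref{growth}--\eqref{taylor} are part of Theorem \ref{sd}.

\subsection{Gibbs measures in a cube}

Let $Q\subset\Z^d$ be any cube with $\ell^d$ sites, $\ell\ge4r+4$. Set $\bar Q=Q\cup\bigcup_i(Q+e_i)$. Let $Q^\circ$ consist of the sites at $\ell^\infty$-distance at least $2r+2$ from $\Z^d\setminus Q$, and let $\partial Q=\bar Q\setminus Q^\circ$.

For $\phi:\bar Q\to\R$, let $H_Q(\phi)$ be the sum of the terms $V(\nabla_i\phi(x))$ with $x\in Q$ and of the terms $W_x(\nabla\phi)$ with $x+\{-r,\dots,r\}^d\subset Q$. It contains every term that involves a height in $Q^\circ$. Let $j^Q(x)$ be its derivative in the variable $\nabla\phi(x)$. Then $j^Q=j$ outside a boundary layer of bounded width. Define
\[
P_Q=\avg_Q\nabla\phi,\quad J_Q=\avg_Qj^Q,\quad A_Q=\avg_Q(j^Q\cdot\nabla\phi)-1,\quad \cE(\phi)=\sum_Q(1+|\nabla\phi|^p).
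\]
The sum in $P_Q$ telescopes, so $P_Q$ depends only on $\phi|_{\partial Q}$. From $(A_1)$--$(A_3)$ and Young's inequality,
\begin{gather}
c\cE-C|Q|\le H_Q\le C\cE,\qquad \sum_Qj^Q\cdot\nabla\phi\ge c\cE-C|Q|,\qquad\sum_Q|j^Q|^{p'}\le C\cE,\label{B1}\\
\Big|H_Q(\phi+t\zeta)-H_Q(\phi)-t\sum_Qj^Q\cdot\nabla\zeta\Big|\le C|t|^{1+\kappa}\big(\cE(\phi)+\cE(\zeta)\big),\qquad|t|\le1.\label{B2}
\end{gather}
The same bounds hold on a torus.

An \emph{extension} of $\psi:\partial Q\to\R$ is a function on $\bar Q$ that agrees with $\psi$ on $\partial Q$. With $\phi$ ranging over these extensions, put
\[
F(\psi)=-\log\int e^{-H_Q(\phi)}d\phi,\qquad\gamma^\psi(d\phi)=e^{F(\psi)-H_Q(\phi)}d\phi,\qquad m(\psi)=\min\cE(\phi).
\]
The function $m$ is convex and $m\ge|Q|$. We write $\mu[\,\cdot\,]$ for the integral against a measure $\mu$.

\begin{lem}\label{box}
We have $|F(\psi)|\le Cm(\psi)$, $\gamma^\psi[e^{c\cE}]\le e^{Cm(\psi)}$ and $\gamma^\psi[\cE]\le Cm(\psi)$. The function $F$ is $C^1$, and for every extension $\zeta$ of $\psi'$,
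\begin{equation}\label{DF}
DF(\psi)\cdot\psi'=\gamma^\psi\Big[\sum_Qj^Q\cdot\nabla\zeta\Big],\qquad
DF(\psi)\cdot\psi=\gamma^\psi\Big[\sum_Qj^Q\cdot\nabla\phi\Big]-|Q^\circ| .
\end{equation}
In particular, $|DF(\psi)\cdot\psi'|\le C(m(\psi)+m(\psi'))$.
\end{lem}
\begin{proof}
Taking the increments $\phi(y)-\phi(y-e_1)$, $y\in Q^\circ$, as new variables gives $\int e^{-c\cE}d\phi\le e^{C|Q|}$. Integrating only over the extensions within uniform distance $1$ of the minimizer of $\cE$ gives $F\le Cm$. The three bounds follow from these facts, \eqref{B1} and Jensen's inequality. For \eqref{DF}, differentiate $F(\psi+t\psi')$ after the substitution $\phi\to\phi+t\zeta$, and $F((1+t)\psi)$ after the substitution $\phi\to(1+t)\phi$.
\end{proof}

\section{Recovering monotonicity at the level of free energies}\label{folding}

Although $H_Q$ need not be convex, its free energy is convex up to an error that is algebraically small.

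\begin{thm}\label{fold}
For all $\psi,\psi':\partial Q\to\R$, with $\bar m=m(\psi)+m(\psi')$,
\begin{gather}
(DF(\psi)-DF(\psi'))\cdot(\psi-\psi')\ge-C\ell^{-\alpha}\bar m,\label{mono}\\
F(\psi')\ge F(\psi)+DF(\psi)\cdot(\psi'-\psi)-C\ell^{-\alpha}\bar m.\label{conv}
\end{gather}
\end{thm}

\begin{proof}
Let $(\phi,\phi')$ have law $\Gamma=\gamma^\psi\otimes\gamma^{\psi'}$, and let $w=\phi-\phi'$. By \eqref{DF} and independence, the left-hand side of \eqref{mono} equals
\begin{equation}\label{X}
\Gamma[X]-2|Q^\circ|,\qquad X=\sum_Q\big(j^Q(\phi)-j^Q(\phi')\big)\cdot\nabla w .
\end{equation}

\emph{The folding map.} Set $R=2\ell^{1/(2p+1)}$ and $\delta=R^{-\kappa/2}$. Let $g$ be the continuous $R$-periodic function with $g(0)=0$ that has slope $\delta$ on $[0,\frac{1+\delta}{1+2\delta}R)$ and slope $-1-\delta$ on $[\frac{1+\delta}{1+2\delta}R,R)$. Then $0\le g\le R$. For $\tau\in[0,R)$, transform the heights at each site of $Q^\circ$ by
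\[
(\phi,\phi')\longmapsto\big(\phi+g(w+\tau),\ \phi'-g(w+\tau)\big),
\]
and leave those on $\partial Q$ unchanged. Let $\Delta_\tau$ be the resulting increase of $H_Q(\phi)+H_Q(\phi')$. The Jacobian at one site is $1+2g'=\pm(1+2\delta)$.

Number the affine pieces of $g$ consecutively by $\Z$, and let $k(y)$ be the number of the piece containing $w(y)+\tau$. Where the pattern $k$ is fixed, the transformation is affine and injective. Since $k$ is prescribed on $\partial Q$, the pattern is determined by its increments in the direction $e_1$. Hence the weights
\[
\varpi(k)=\prod_{y\in Q^\circ}\frac{R-1}{R+1}\,R^{-|k(y)-k(y-e_1)|}
\]
sum to $1$. Changing variables separately for each pattern gives
$\Gamma[\varpi(k)(1+2\delta)^{|Q^\circ|}e^{-\Delta_\tau}]\le1$. By Jensen's inequality,
\begin{equation}\label{jensen}
\Gamma[\Delta_\tau]\ge|Q^\circ|\log(1+2\delta)+\Gamma[\log\varpi(k)].
\end{equation}

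Now average over $\tau$, uniformly in $[0,R)$, and denote this average by $\E_\tau$. As $g$ has two corners per period,
\begin{equation}\label{cross}
\E_\tau|k(y+e_i)-k(y)|=2|\nabla_iw(y)|/R .
\end{equation}
By Lemma \ref{box}, it follows that $\E_\tau\Gamma[\log\varpi(k)]\ge-CR^{-1}(\log R)\,\bar m$.

\emph{The change of energy.} Consider one term $U$ of $H_Q$. Let $a,b$ be its arguments for $\phi,\phi'$, let $\tilde a,\tilde b$ be the transformed arguments, and let $Z=1+|a|+|b|$. Call the term inner if all the heights it involves sit in $Q^\circ$. We claim that
\begin{equation}\label{term}
\E_\tau[U(\tilde a)+U(\tilde b)]-U(a)-U(b)\le\delta\,(DU(a)-DU(b))\cdot(a-b)+C(\delta^{1+\kappa}+R^{-\kappa})Z^p,
\end{equation}
with an additional $CR^{2p}$ on the right if the term is not inner.

Put $u(s)=U(a+s(a-b))+U(b-s(a-b))$. Then $u(-1-\delta)=u(\delta)$, and $(A_3)$ gives
\[
u(\delta)-u(0)\le\delta\,(DU(a)-DU(b))\cdot(a-b)+C\delta^{1+\kappa}Z^p .
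\]
For an inner term $U=V$, the transformed energy is $u(s)$ for some $s\in[-1-\delta,\delta]$. It is at most $u(\delta)$ by convexity.

For an inner term $U=W_x$, the transformed energy equals $u(\delta)$ if $k$ is constant on the sites involved. By \eqref{cross}, this fails with probability at most $\min(1,CZ/R)\le C(Z/R)^\kappa$. When it fails, the two quantities differ by at most $CZ^{p-\kappa}$, by $(A_2)$ and $|g'|\le2$.

For a term that is not inner, each gradient component moves by at most $R$, so the left-hand side of \eqref{term} is at most $CR(R+Z)^{p-1}$. Moreover $(DU(a)-DU(b))\cdot(a-b)\ge-CZ^{p-\kappa}$, by $(A_1)$ or $(A_2)$. Treating $Z\ge R^2$ and $Z<R^2$ separately, we find
\[
R(R+Z)^{p-1}+Z^{p-\kappa}\le C(R^{-\kappa}Z^p+R^{2p}),
\]
and the claim is proved.

At most $C\ell^{d-1}$ terms are not inner, and $\ell^{d-1}R^{2p}\le C|Q|/R$. Summing \eqref{term} and comparing with \eqref{jensen}, we get
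\[
\delta\,\Gamma[X]\ge|Q^\circ|\log(1+2\delta)-C(\delta^{1+\kappa}+R^{-\kappa}\log R)\,\bar m .
\]
Since $\log(1+2\delta)\ge2\delta-2\delta^2$, dividing by $\delta$ and using \eqref{X} gives \eqref{mono}.

\emph{Convexity.} Let $\psi_t=\psi+t(\psi'-\psi)$, so that $m(\psi_t)\le\bar m$ for $t\in[0,1]$. By \eqref{mono} and Lemma \ref{box},
\[
(DF(\psi_t)-DF(\psi))\cdot(\psi'-\psi)\ge-C\min(1,\ell^{-\alpha}/t)\,\bar m .
\]
Integration over $t\in[0,1]$ gives \eqref{conv}, with a smaller $\alpha$.
\end{proof}

It follows that the mean stress concentrates, whether or not phases coexist.

\begin{lem}\label{conc}
For every $\psi$, $\ \gamma^\psi\big[\,|J_Q-\gamma^\psi[J_Q]|\,\big]\le C\ell^{-\alpha}m(\psi)/|Q|$.
\end{lem}
\begin{proof}
Let $|v|=1$, $\zeta(x)=v\cdot x$, $0<t\le1$, and
\[
X=t|Q|\,v\cdot\gamma^\psi[J_Q]-H_Q(\phi+t\zeta)+H_Q(\phi).
\]
Inequality \eqref{conv} with $\psi'=\psi+t\zeta$ says that $\log\gamma^\psi[e^X]\le C\ell^{-\alpha}m(\psi)$. Hence
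$\gamma^\psi[X_+]\le\log(1+\gamma^\psi[e^X])\le C\ell^{-\alpha}m(\psi)$. By \eqref{B2},
\[
\gamma^\psi\big[(v\cdot(\gamma^\psi[J_Q]-J_Q))_+\big]\le C(\ell^{-\alpha}/t+t^\kappa)\,m(\psi)/|Q| .
\]
Take $t=\ell^{-\alpha/2}$ and $v=\pm e_i$.
\end{proof}

\section{A self-dual inequality for Gibbs measures}\label{selfdual}

We shall test \eqref{conv} against the tilted measures on a large torus. Let $n\ge2\ell$ be a multiple of $r$. Let $\nu=\nu_{n,\xi}$ be the law of $\phi(x)=\xi\cdot x+\tilde\phi(x)$, where $\tilde\phi$ is $n$-periodic and distributed according to the integrand of $Z_n(\xi)$. Heights are regarded modulo constants. The law of $\nabla\phi$ is $r\Z^d$-invariant, and given $\Psi=\phi|_{\partial Q}$, the heights in $Q^\circ$ have law $\gamma^\Psi$.

Differentiating $Z_n$, and integrating by parts in the $n^d-1$ free heights, gives
\begin{equation}\label{thermo}
\avg_{\T_n}\nu[j]=D\sigma_n(\xi),\qquad\avg_{\T_n}\nu[j\cdot\nabla\phi]=\xi\cdot D\sigma_n(\xi)+1-n^{-d}.
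\end{equation}
Together with \eqref{B1} and periodicity, these identities show that $\nu[|\nabla\phi(x)|^p]\le C(1+|\xi|^p)$ for all $x$, and that $\sigma_n$ satisfies \eqref{growth}. By Jensen's inequality and \eqref{B2}, $\sigma_n$ also satisfies \eqref{taylor}. All these bounds are uniform in $n$.

\begin{lem}\label{ref}
For $|\xi|\le M$ and all $\psi$, we have $\nu[m(\Psi)]\le C|Q|$, $|\nu[P_Q]-\xi|\le C/\ell$, and
\begin{align*}
\nu[DF(\Psi)\cdot\Psi]&=|Q|\,\xi\cdot D\sigma_n(\xi)+O(\ell^{-1}|Q|),\\
DF(\psi)\cdot\nu[\Psi]&=|Q|\,\xi\cdot\gamma^\psi[J_Q]+O(\ell^{-\alpha}m(\psi)),\\
\nu[DF(\Psi)\cdot\psi]&=|Q|\,D\sigma_n(\xi)\cdot P_Q(\psi)+O(\ell^{-\alpha}m(\psi)).
\end{align*}
\end{lem}
\begin{proof}
The two bounds and the first identity follow from periodicity, \eqref{DF} and \eqref{thermo}.

Up to a constant, $\nu[\phi(x)]=\xi\cdot x+e(x)$, where $e$ is $r\Z^d$-periodic and $|e|\le C$. Apply \eqref{DF} to the extension $\xi\cdot x+e\mathbf 1_{\partial Q}$ of $\nu[\Psi]$. The error in the second identity is then at most $C\sum\gamma^\psi[|j^Q|]$, the sum running over a layer of $C\ell^{d-1}$ sites. By H\"older's inequality, this is at most $C\ell^{-1/p}m(\psi)$.

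Finally, $\nu[DF(\Psi)\cdot\psi]=\sum_Q\nu[j^Q]\cdot\nabla\zeta$ for every extension $\zeta$ of $\psi$. The field $\nu[j^Q]$ is bounded, and off a boundary layer it agrees with a periodic field of mean $D\sigma_n(\xi)$. Let $\zeta_0$ be the extension that minimizes $\cE$. For $x\in Q^\circ$, choose $\zeta(x)$ to be the average of $\zeta_0$ over $x+\{0,\dots,r-1\}^d$. Transferring this average to the periodic field turns the sum into $D\sigma_n(\xi)\cdot\sum_Q\nabla\zeta_0$, with an error at most $C\sum|\nabla\zeta_0|$ over a layer of $C\ell^{d-1}$ sites. This error is at most $C\ell^{-1/p'}m(\psi)$.
\end{proof}

\begin{thm}\label{sd}
The limit $\sigma=\lim\sigma_n$ exists, is convex and $C^1$, and satisfies \eqref{growth} and \eqref{taylor}. For every $M$, the function
\[
G_Q=L_M(P_Q,J_Q)-A_Q
\]
satisfies, for every boundary condition $\psi$,
\begin{equation}\label{sdineq}
\gamma^\psi[G_Q]\le C\ell^{-\alpha}m(\psi)/|Q| .
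\end{equation}
\end{thm}
\begin{proof}
Let $\Phi_n(\xi)=\nu_{n,\xi}[F(\Psi)]/|Q|$, and let $|\xi|,|\eta|\le M$. Apply \eqref{conv} to the pair $(\Psi,\psi)$ under $\nu_{n,\eta}$, and to the pair $(\psi,\Psi)$ under $\nu_{n,\xi}$. By Lemma \ref{ref} and \eqref{DF},
\begin{align}
F(\psi)/|Q|&\ge\Phi_n(\eta)+D\sigma_n(\eta)\cdot(P_Q(\psi)-\eta)-C\ell^{-\alpha}m(\psi)/|Q|,\label{a}\\
\gamma^\psi[A_Q]&\ge F(\psi)/|Q|+\xi\cdot\gamma^\psi[J_Q]-\Phi_n(\xi)-C\ell^{-\alpha}m(\psi)/|Q|.\label{b}
\end{align}
Integrating \eqref{a} in $\psi$ under $\nu_{n',\xi}$, where $n'\ge 2\ell$ is also a multiple of $r$, gives
\begin{equation}\label{c}
\Phi_{n'}(\xi)\ge\Phi_n(\eta)+D\sigma_n(\eta)\cdot(\xi-\eta)-C\ell^{-\alpha}.
\end{equation}
With $\xi=\eta$, this yields $|\Phi_n-\Phi_{n'}|\le C\ell^{-\alpha}$. With $n=n'$ and \eqref{taylor}, used in both orders, it shows that the values of $\Phi_n-\sigma_n$ at $\xi$ and $\eta$ differ by at most $C(\ell^{-\alpha}+|\xi-\eta|^{1+\kappa})$. Join $0$ to $\xi$ in $\lceil\ell^{\alpha/2}\rceil$ equal steps and decrease $\alpha$, to obtain
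\begin{equation}\label{d}
|\Phi_n(\xi)-\Phi_n(0)-\sigma_n(\xi)|\le C\ell^{-\alpha}.
\end{equation}
Since $\ell$ and $M$ are arbitrary, $\sigma_n$ converges locally uniformly. By \eqref{c}, \eqref{d} and \eqref{taylor}, every limit point $q$ of $D\sigma_n(\eta)$ satisfies
\[
0\le\sigma(\xi)-\sigma(\eta)-q\cdot(\xi-\eta)\le C|\xi-\eta|^{1+\kappa}.
\]
Thus $\sigma$ is convex and differentiable, $D\sigma_n\to D\sigma$, and \eqref{growth}--\eqref{taylor} pass to the limit.

Now add \eqref{a} and \eqref{b}, use \eqref{d}, let $n\to\infty$, and take the supremum over $\xi$ and $\eta$. The result is
\[
\gamma^\psi[A_Q]\ge L_M(P_Q(\psi),\gamma^\psi[J_Q])-C\ell^{-\alpha}m(\psi)/|Q| .
\]
As $L_M$ is Lipschitz, Lemma \ref{conc} gives \eqref{sdineq}.
\end{proof}

\section{Variational estimate of the hydrodynamic error}

From now on $\ell=\lfloor(\log N)^{1/(d+1)}\rfloor$, $Q=\{0,\dots,\ell-1\}^d$ and $Sg(x)=\avg_{x+Q}g$. Let $P^N(t,\theta)$ and $J^N(t,\theta)$ be the values of $S\nabla\phi$ and $Sj$ at the site $\lfloor N\theta\rfloor$ and at time $N^2t$.

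\begin{thm}\label{main}
Assume $(A_1)$--$(A_3)$. There is $\alpha=\alpha(d,p,\kappa)>0$, and for all $M_0,T\ge1$ there is $C=C(d,p,\kappa,K,r,M_0,T)$, with the following property. Let $h_0$ and $f$ have supremum norms and Lipschitz constants at most $M_0$. Let $N\ge C$ be a multiple of $r$, and let $\phi_0$ be square integrable and independent of the Brownian motions. Then for all $t\le T$,
\begin{multline*}
\E\|h^N(t)-h(t)\|^2+\frac1C\,\E\int_0^t\!\!\int_{\T^d}\Theta\big(J^N-D\sigma(\nabla h)\big)\\
\le\E\|h^N(0)-h_0\|^2+\frac{C}{(\log N)^\alpha}\big(1+\E\|h^N(0)\|^2\big).
\end{multline*}
\end{thm}

By conditioning, we may take $\phi_0$ to be deterministic. Put $Y=1+\|h^N(0)\|^2$, $M=M_0(1+T)+1$ and $f_N(x)=N^{-1}f(x/N)$. Apply It\^o's formula to the powers of $|\phi|^2=\sum\phi(x)^2$, and use \eqref{B1}, the bound $2\sum f_N\phi\le N^{-2}|\phi|^2+CN^d$ and Gronwall's lemma. This shows that \eqref{sde} does not explode, and that for every integer $k\ge1$,
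\begin{equation}\label{apriori}
\sup_{s\le N^2T}\E|\phi_s|^{2k}\le C_k(N^{d+2}Y)^k,\qquad\int_0^{N^2T}\E\sum_x|\nabla\phi_s(x)|^p\,ds\le CN^{d+2}Y .
\end{equation}
To transfer \eqref{sdineq} to the dynamics, we use a quantitative form of the entropy production method of Guo, Papanicolaou and Varadhan \cite{GPV}.

\subsection{Entropy production and local equilibrium}

Let $\mathbb X=\{\phi:\sum\phi=0\}$, and let $\mu_s$ be the law of the orthogonal projection of $\phi_s$ on $\mathbb X$. For a law $\mu$ on $\mathbb X$ with density $\rho$, extended so as to be invariant under adding constants, set
\[
\cD(\mu)=\sum_y\mu\Big[\Big|\frac{\partial}{\partial\phi(y)}\big(\log\rho+\cH(\nabla\phi)\big)\Big|^2\Big].
\]

\begin{lem}\label{fisher}
We have $\int_{1/N}^TN^{-d}\cD(\mu_{N^2t})\,dt\le CY/N$.
\end{lem}
\begin{proof}
The projected process is the Langevin diffusion on $\mathbb X$ for $H_f=\cH(\nabla\phi)-\sum f_N\phi$. It is reversible for $\pi=Z_f^{-1}e^{-H_f}d\phi$. The $\ell^1$ Poincar\'e inequality gives $|\sum f_N\phi|\le C\sum|\nabla\phi|$ on $\mathbb X$, so $H_f$ obeys the two-sided bound in \eqref{B1}. Integrating along a spanning tree then gives $\log Z_f\le CN^d$.

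By \eqref{apriori}, there is $s_0\in[1,N]$ with $\mu_{s_0}[H_f]\le CN^{d+1}Y$. Also by \eqref{apriori}, $\mu_s[|DH_f|^2]\le1/\tau$ for all $s\le N$, where $\tau=(NY)^{-C}\le1$. Condition on the position $y$ at time $s_0-\tau$. By Girsanov's theorem, the relative entropy of the conditional law at time $s_0$, with respect to the Gaussian of mean $y$ and covariance $2\tau\,\mathrm{Id}$, has expectation at most $1/4$. The density of this Gaussian is at most $\tau^{-N^d/2}$. By convexity of the entropy,
\[
\mathrm{Ent}(\mu_{s_0}|\pi)\le\tfrac14+\tfrac12N^d\log(1/\tau)+\mu_{s_0}[H_f]+\log Z_f\le CN^{d+1}Y .
\]
Let $\cD_f$ be the Fisher information relative to $\pi$. The entropy dissipation inequality for reversible diffusions \cite{BGL} states that $\int_{s_0}^\infty\cD_f(\mu_s)\,ds\le\mathrm{Ent}(\mu_{s_0}|\pi)$. Since $\cD\le2\cD_f+CN^{d-2}$, the lemma follows on setting $s=N^2t$.
\end{proof}

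\begin{lem}\label{loceq}
We have $G_{x+Q}\le C$ pointwise. For every $\mu$ with $\cD(\mu)<\infty$,
\[
\avg_{x\in\T_N}\mu[G_{x+Q}]\le C\ell^{-\alpha}+e^{C\ell^d}\big(N^{-d}\cD(\mu)\big)^{1/2}.
\]
\end{lem}
\begin{proof}
Fix one translate of $Q$ and write $G$ for the corresponding function. By \eqref{B1} and Young's inequality, $|G|\le C\cE/|Q|$ and $G\le C-c\cE/|Q|$. So $G\le0$ where $\cE\ge K_0|Q|$, for some constant $K_0$. We claim that for all $\psi$ and all $u$ with $\gamma^\psi[u^2]=1$,
\begin{equation}\label{claim}
\gamma^\psi[Gu^2]\le C\ell^{-\alpha}+e^{C\ell^d}\gamma^\psi[|Du|^2]^{1/2}.
\end{equation}
If $m(\psi)\ge K_0|Q|$, the left-hand side is non-positive. Otherwise, Lemma \ref{box} provides a constant $K_1\ge K_0$ such that the set $\Omega=\{\cE<K_1|Q|\}$ satisfies $\gamma^\psi[\cE\mathbf 1_{\Omega^c}]\le|Q|e^{-|Q|}$. Then $\gamma^\psi(\Omega)\ge\frac12$, and $\gamma^\psi[G\mathbf 1_\Omega]\le C\ell^{-\alpha}$ by Theorem \ref{sd}.

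The set $\Omega$ is convex, its diameter is at most $C\ell^C$, and $H_Q$ oscillates on it by at most $C\ell^d$. On a convex domain, the Poincar\'e constant for Lebesgue measure is at most the squared diameter \cite{PW}. Hence, if $\bar u$ is the mean of $u$ under $\gamma^\psi(\cdot\,|\,\Omega)$,
\[
\gamma^\psi[(u-\bar u)^2\mathbf 1_\Omega]\le e^{C\ell^d}\gamma^\psi[|Du|^2],\qquad\bar u^2\le2 .
\]
Now $\gamma^\psi[Gu^2]\le\bar u^2\gamma^\psi[G\mathbf 1_\Omega]+C\gamma^\psi[|u^2-\bar u^2|\mathbf 1_\Omega]$, and the Cauchy--Schwarz inequality gives \eqref{claim}.

Apply \eqref{claim} with $u^2$ the density of the conditional law of $\mu$ in $x+Q^\circ$, given the other heights. The expectation of $4\gamma^\psi[|Du|^2]$ is the part of $\cD(\mu)$ coming from the sites $y\in x+Q^\circ$. Its average over $x$ is $|Q^\circ|N^{-d}\cD(\mu)$, and Jensen's inequality concludes the proof.
\end{proof}

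\subsection{End of the proof of Theorem \ref{main}}

Since $e^{C\ell^d}\le C'N^{1/4}$, Lemmas \ref{fisher} and \ref{loceq} give $\E\int_0^t\avg_xG_{x+Q}\le C\ell^{-\alpha}Y$. Here we used $G\le C$ on the time interval $[0,1/N]$. In $J_{x+Q}$ and $A_{x+Q}$ we may replace $j^{x+Q}$ by $j$. Indeed, only a boundary layer is affected, so after averaging over $x$ and integrating in time the error is $O(Y/\ell)$ by \eqref{apriori}. It\^o's formula \eqref{ito} then shows that the truncated form of the functional \eqref{BE} is small:
\begin{equation}\label{null}
\E\Big[\int_0^t\!\!\int\big(L_M(P^N,J^N)-fh^N\big)+\tfrac12\|h^N(t)\|^2-\tfrac12\|h^N(0)\|^2\Big]\le C\ell^{-\alpha}Y .
\end{equation}

We next pair the process with $h$. Write $q=D\sigma(\nabla h)$, and recall that $|\nabla h|\le M-1$. Let $\widehat g$ denote the multilinear interpolation of a lattice function $g$, with nodes $x/N$, and put $u=N^{-1}\widehat{S\phi}$. By \eqref{sde},
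\[
du=\big(\dv\tilde J+N\widehat{Sf_N}\big)\,dt+d(\text{martingale}),\qquad\tilde J_i(\theta)=\int_0^1\widehat{Sj_i}(\theta-\lambda e_i/N)\,d\lambda .
\]
The process $u$ lives in a finite-dimensional space of Lipschitz functions, each of which is an admissible test function in \eqref{pde}. The product rule therefore gives
\[
\E\int u(t)h(t)-\int u(0)h_0=\E\int_0^t\!\!\int\big(-\tilde J\cdot\nabla h-\nabla u\cdot q+N\widehat{Sf_N}\,h+fu\big).
\]
Each component of $\nabla u(\theta)$ or $\tilde J(\theta)$ is a convex combination of the corresponding block averages at sites within a bounded distance of $N\theta$. Hence
\[
\|\nabla u-P^N\|_{L^1}+\|\tilde J-J^N\|_{L^1}\le C\ell^{-1}\avg(1+|\nabla\phi|^p).
\]
Moreover, $u$ is obtained from $h^N$ by a doubly stochastic kernel of range $C\ell/N$. So $|\int(u-h^N)\zeta|\le C(\ell/N)\|h^N\|$ for $\zeta=h$ and $\zeta=f$. Similarly $|N\widehat{Sf_N}-f|\le C\ell/N$. Using \eqref{apriori}, we obtain
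\begin{equation}\label{pair}
\E\int h^N(t)h(t)-\int h^N(0)h_0=\E\int_0^t\!\!\int\big(-J^N\cdot\nabla h-P^N\cdot q+fh+fh^N\big)+O(Y/\ell).
\end{equation}
Add to \eqref{null} the energy identity $\frac12\|h(t)\|^2-\frac12\|h_0\|^2=\int_0^t\!\int(fh-q\cdot\nabla h)$, and subtract \eqref{pair}. The terms containing $f$ cancel, leaving
\begin{multline*}
\tfrac12\E\|h^N(t)-h(t)\|^2+\E\int_0^t\!\!\int\big(L_M(P^N,J^N)-\nabla h\cdot J^N-q\cdot P^N+\nabla h\cdot q\big)\\
\le\tfrac12\|h^N(0)-h_0\|^2+C\ell^{-\alpha}Y .
\end{multline*}
Lemma \ref{gap} and the choice of $\ell$ complete the proof. \qed

\section{Applications to some non-convex potentials}\label{examples}

In these examples $\cH=\sum_{x,i}\mathcal V(\nabla_i\phi(x))$, and additive constants are ignored.

\begin{ex}
The double well $\mathcal V(z)=\beta(z^2-1)^2$ satisfies $(A_1)$--$(A_3)$ for every $\beta>0$, with $V(z)=\beta z^4$, $p=4$ and $\kappa=1$.
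\end{ex}

\begin{ex}
Suppose, as in \cite{DNV}, that $\mathcal V=V+g$ with $0<c_-\le V''\le c_+$ and with $g',g''$ bounded. Then Theorem \ref{main} applies with $p=2$ and $\kappa=1$. This includes $z^2/2-\lambda\cos z$ for every $\lambda$, and the potentials
\[
e^{-\mathcal V(z)}=\rho\,e^{-k_1z^2/2}+(1-\rho)\,e^{-k_2z^2/2}
\]
of \cite{BK}. For fixed $k_1,k_2>0$, the estimate is locally uniform in $\rho\in(0,1)$, including at a point of coexistence.
\end{ex}

In each case, approximating $h_0$ by Lipschitz functions and using \eqref{contract} also gives convergence, without a rate, whenever $h^N(0)$ tends in mean square to some $h_0\in L^2$.

\section{Logarithmic lower bounds driven by metastability}

Let $d\ge2$, $\chi(x)=(-1)^{x_1+\dots+x_d}$ and $\Delta=\dv\nabla$. For a large constant $\beta$ and $0\le\eps\le1$, consider
\begin{equation}\label{model}
\cH^\eps=\frac12\sum_x|\nabla\phi(x)|^2-\sum_x\log\cosh b_x,\qquad b_x=-\beta\chi(x)\Delta\phi(x)+\eps\nabla_1\phi(x).
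\end{equation}
Conditions $(A_1)$--$(A_3)$ hold with $p=2$, $\kappa=1$, $r=2$ and a constant $K$ that does not depend on $\eps$. We take $f(\theta)=\eps\sin2\pi\theta_1$ and $t_0=1/20$, and $\sigma$ is the surface tension of $\cH^\eps$. The next result says that an accuracy of order $\eps$ can require a system of size exponential in $1/\eps$.

\begin{thm}\label{lower}
There are $\beta,M_0,\eps_0>0$, depending only on $d$, with the following property. Let $0<\eps\le\eps_0$, and let $N$ be even with $\eps^{-4}\le N\le e^{1/\eps}$. Then there are a deterministic $\phi_0$ and a function $h_0$, with supremum norm and Lipschitz constant at most $M_0$, such that
\[
\|h^N(0)-h_0\|^2\le N^{-1}\qquad\text{and}\qquad\E\|h^N(t_0)-h(t_0)\|^2\ge10^{-5}\eps^2 .
\]
In particular, the choice $\eps=1/\log N$ shows that Theorem \ref{main} fails for every $\alpha>2$.
\end{thm}

The model hides an Ising system whose two phases prefer opposite slopes. Mixing these phases makes $\sigma$ almost flat, so the solution of \eqref{pde} yields to the force. A sample prepared in one phase resists it until the other phase nucleates. We describe such a sample by a restricted ensemble, an idea of Penrose--Lebowitz \cite{PL} and Capocaccia--Cassandro--Olivieri \cite{CCO}.

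\subsection{The hidden Ising model}

We use the Hubbard--Stratonovich transformation. Write $2\cosh b_x=\sum_{\omega(x)=\pm1}e^{\omega(x)b_x}$. Then the equilibrium measure $\pi$ on $\mathbb X$ is the marginal of a law $\hat\pi$ on pairs $(\phi,\omega)$ with density proportional to
\[
\exp\Big(-\tfrac12|\nabla\phi|^2+\big\langle\nabla\phi,\ \beta\nabla(\chi\omega)+\eps\omega e_1+\nabla v\big\rangle\Big).
\]
Norms and brackets of lattice fields are those of $\ell^2(\T_N)$. Here $v=f_N/\lambda$ solves $-\Delta v=f_N$, where $\lambda=4\sin^2(\pi/N)\ge36N^{-2}$ is the spectral gap of $-\Delta$.

Let $\Pi$ be the orthogonal projection on gradient fields, and define $w_\omega\in\mathbb X$ by $\nabla w_\omega=\Pi(\omega e_1)$. The kernel of $\Pi$ consists of second differences of the Green function of $\T_N$, which are $O((1+|x|)^{-d})$. Thus
\begin{equation}\label{CZ}
\max_x|\nabla w_\omega(x)|\le C_d\log N,\qquad\max_x|\nabla v(x)|\le C_d\,\eps .
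\end{equation}
Given $\omega$, the field $\phi$ is a Gaussian free field shifted by $\beta\chi\omega+\eps w_\omega+v$, modulo constants. Integrating it out gives $\omega$ a weight $\exp(\frac12|\beta\nabla(\chi\omega)+\eps\nabla w_\omega+\nabla v|^2)$. On expanding the square, this is proportional to
\begin{equation}\label{ising}
\exp\Big(\sum_{x,i}\mathsf J_{x,i}\,\omega(x)\omega(x+e_i)+\mathcal W(\omega)\Big),
\end{equation}
where
\[
\mathsf J_{x,i}=\beta^2-\beta\eps\chi(x)\mathbf 1_{i=1}\ge\beta^2-\beta,\qquad
\mathcal W(\omega)=\tfrac12\eps^2|\nabla w_\omega|^2+\eps\langle\omega,\nabla_1v\rangle+\beta\langle\chi\omega,f_N\rangle .
\]

\begin{lem}\label{flat}
If $\beta$ is large, then $\sigma(ze_1)\le10^{-4}\eps^2$ for $|z|\le\eps$.
\end{lem}
\begin{proof}
Let $\E_n$ refer to the nearest-neighbour Ising model on $\T_n$ with couplings $\mathsf J$ and no field. By Griffiths' inequality and the Peierls argument (see \cite{FV}), $\liminf_n\E_n|\avg\omega|\ge1-10^{-4}$ for large $\beta$. The Gaussian integration above, now with a tilt and without force, gives
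\[
Z_n(ze_1)=c_n\,e^{-n^dz^2/2}\ \E_n\exp\Big(\eps z\sum\omega+\tfrac12\eps^2|\nabla w_\omega|^2\Big),
\]
with $c_n$ independent of $z$. Since $0\le|\nabla w_\omega|^2\le n^d$, spin-flip symmetry and Jensen's inequality give
\[
Z_n(\pm\eps e_1)/Z_n(0)\ge\tfrac12\exp\big(\eps^2n^d(\E_n|\avg\omega|-1)\big).
\]
So $\sigma(\pm\eps e_1)\le10^{-4}\eps^2$, and we conclude by convexity.
\end{proof}

\subsection{An almost stationary restricted ensemble}

A \emph{cluster} is a nearest-neighbour component of $\{\omega=-1\}$. Let $n_0=\lceil\log N\rceil$, and let $\cR$ be the event that all clusters have $\ell^\infty$-diameter at most $n_0$. Put $\hat\mu=\hat\pi(\cdot\,|\,\cR)$, and let $\mu$ be its $\phi$-marginal. A site $x$ is \emph{pivotal} for $\omega\in\cR$ if flipping $\omega(x)$ leads out of $\cR$.

\begin{lem}\label{peierls}
If $\beta$ is large and $\eps_0$ is small, then for $\eps,N$ as in Theorem \ref{lower} and all $x$,
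\[
\hat\mu(\omega(x)=-1)\le10^{-4},\qquad\hat\mu(x\text{ is pivotal})\le N^{-d-4}.
\]
\end{lem}
\begin{proof}
On $\cR$, each cluster can be regarded as a subset of $\Z^d$. Its \emph{hull} is its union with the finite components of its complement. Fix a possible hull $\Lambda$, and let $k$ be the number of bonds leaving it. Each line parallel to $e_1$ that meets $\Lambda$ contains at most $n_0+1$ of its sites and at least two of these bonds. So $|\Lambda|\le n_0k$.

Suppose that $\Lambda$ is a hull of $\omega\in\cR$, and flip all the spins in $\Lambda$. The new configuration lies in $\cR$, because each new cluster is contained in $\Lambda$. The first sum in \eqref{ising} increases by at least $2(\beta^2-\beta)k$. By \eqref{CZ} and $\eps\log N\le1$, the term $\mathcal W$ changes by at most
\[
C_d(\eps^2\log N+\beta/N)\,|\Lambda|\le C_d'(1+\beta)\,k .
\]
The flip is injective, so for large $\beta$ we get $\hat\mu(\Lambda\text{ is a hull})\le e^{-\beta^2k}$.

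The number of finite connected sets with connected complement that contain a given site and have $k$ boundary bonds is at most $C_d^k$ \cite{LM}. Summing over $k$ gives the first bound. If $x$ is pivotal, then a neighbour of $x$ belongs to a cluster of diameter at least $n_0/2-1$. Since $d\ge2$, the hull of this cluster has $k\ge n_0$. Summing over $k\ge n_0$ gives the second bound, for $\beta$ large.
\end{proof}

We now fix $\beta$, and let constants depend on it.

\begin{lem}\label{stay}
If $\phi_0$ has law $\mu$, then $\|\mu_s-\mu\|_{TV}\le C/N$ for all $s\le N^2$.
\end{lem}
\begin{proof}
The density of $\mu$ with respect to $\pi$ is proportional to $u(\phi)=\hat\pi(\cR\,|\,\phi)$. Given $\phi$, the spins are independent under $\hat\pi$, with means $\tanh b_x$. So $u$ is a smooth positive function of the $b_x$, and
\[
\frac{\partial\log u}{\partial b_x}=\hat\mu[\omega(x)\,|\,\phi]-\tanh b_x .
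\]
Condition further on the other spins. Unless $x$ is pivotal, the restriction to $\cR$ does not affect the law of $\omega(x)$. The derivative is therefore at most $2\hat\mu(x\text{ is pivotal}\,|\,\phi)$ in absolute value. As the map $\phi\mapsto b$ is bounded on $\ell^2$, Lemma \ref{peierls} gives $\mu[|D\log u|^2]\le CN^{-4}$.

Adding the bounded drift $D\log u$ to the projected dynamics makes $\mu$ stationary. By Girsanov's theorem, the relative entropy of this stationary process on $[0,s]$, with respect to the original one started from $\mu$, is $\frac s4\mu[|D\log u|^2]\le CN^{-2}$. Pinsker's inequality finishes the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{lower}}

We first use random data. Let $(\phi_0,\omega)$ have law $\hat\mu$, and let $h_0$ be the multilinear interpolation of $N^{-1}(\eps w_\omega+v)$. It has mean zero, so by \eqref{CZ} its supremum norm and Lipschitz constant are at most some $M_0=M_0(d)$. Write $\tn{g}=(\E\|g\|^2)^{1/2}$. The Gaussian free field on $\T_N$ has variance at most $C\log N$, and hence
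\begin{equation}\label{init}
\tn{h^N(0)-h_0}^2\le CN^{-2}\log N .
\end{equation}
Let $\varrho$ be the fraction of minus spins. Since $\nabla w_\omega=\Pi((\omega-1)e_1)$ and $\lambda\ge36N^{-2}$,
\[
\|h_0\|\le\eps\Big(\frac{\sqrt\varrho}{3}+\frac1{36\sqrt2}\Big).
\]
Thus $\|h_0\|\le\eps$ always, and $\tn{h_0}\le\eps/40$ by Lemma \ref{peierls}.

\emph{The macroscopic solution moves.} Let $h_*=\frac{\eps}{2\pi}\sin2\pi\theta_1$. By Lemma \ref{flat}, $\sigma(\nabla h_*)\le10^{-4}\eps^2$, while $\int\sigma(\nabla h)\ge\sigma(0)=0$ by Jensen's inequality. The convexity of $\sigma$ gives
\[
\frac{d}{dt}\,\tfrac12\|h-h_*\|^2\le\int\big(\sigma(\nabla h_*)-\sigma(\nabla h)\big)+\int f(h-h_*)
\le10^{-4}\eps^2+\|f\|\,\|h\|-\frac{\eps^2}{4\pi}.
\]
Here $\|f\|=\eps/\sqrt2$, and $\|h(t)\|\le\|h_0\|+t\|f\|$ by \eqref{contract}. For $t\le t_0$, the expectation of the right-hand side is at most
\[
\eps^2\Big(10^{-4}+\frac1{40\sqrt2}+\frac1{40}-\frac1{4\pi}\Big)\le-\frac{\eps^2}{40}.
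\]
So $\tn{h(t_0)-h_*}^2\le\tn{h_0-h_*}^2-\eps^2/400$. Since $\tn{h_0-h_*}\le\eps/4$, this implies
\begin{equation}\label{moves}
\tn{h(t_0)-h_*}\le\tn{h_0-h_*}-\eps/200 .
\end{equation}

\emph{The microscopic law does not.} As $h_*$ has mean zero, subtracting the mean of $h^N$ can only decrease $\|h^N-h_*\|$. By Lemma \ref{stay},
\[
\tn{h^N(t_0)-h_*}^2\ge\E\min\big(1,\|h^N(0)-h_*\|^2\big)-C/N .
\]
Since $\|h_0-h_*\|\le1$, we have $\min(1,\|h^N(0)-h_*\|)\ge\|h_0-h_*\|-\|h^N(0)-h_0\|$. With \eqref{init}, this gives $\tn{h^N(t_0)-h_*}\ge\tn{h_0-h_*}-CN^{-1/2}$. Comparing with \eqref{moves}, and using $N\ge\eps^{-4}$,
\begin{equation}\label{final}
\tn{h^N(t_0)-h(t_0)}\ge\eps/200-C\eps^2 .
\end{equation}

It remains to select deterministic data. By \eqref{apriori}, the conditional expectation of $\|h^N(t_0)-h(t_0)\|^2$ given $(\phi_0,\omega)$ is at most $C(1+\|h^N(0)-h_0\|^2)$. By \eqref{init}, the event $\{\|h^N(0)-h_0\|^2>1/N\}$ therefore contributes at most $CN^{-1}\log N\le C\eps^3$ to the square of the left-hand side of \eqref{final}. As $200^{-2}>10^{-5}$, some $(\phi_0,\omega)$ outside this event has the required property when $\eps_0$ is small. \qed

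\end{document}
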